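\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\M}{{\rm M}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\pr}{{\rm pr}\,}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\td}{{\rm tr.deg}}
\newcommand{\dd}{\partial}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\pf}{\medskip\noindent{\bf Proof. }}

\title{The trichotomy for analytic Zariski structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a one-dimensional irreducible analytic Zariski structure in a countable language is either locally modular or, outside a countable set, a countable cover of the line over a pure algebraically closed field. Presmoothness is not assumed. It follows that neither the complex exponential field nor a pseudo-exponential field is such a structure, contrary to a conjecture of Zilber. We also show that groups in this class are abelian, and that those which are not locally modular are covers of algebraic groups.
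\end{abstract}

\maketitle

Hrushovski and Zilber \cite{HZ} proved that a one-dimensional Noetherian Zariski geometry is either locally modular or a finite cover of an algebraic curve. Analytic Zariski structures are a non-Noetherian version of these geometries. They first appeared in \cite{PZ}, and received their present axioms in \cite[Ch.~6]{Zb} and \cite{Z}. Universal covers of algebraic groups give examples (\cite[\S3]{Z}, \cite{Ga}). The class was also expected to contain fields with transcendental functions and structures obtained by Hrushovski's construction.

In \cite{Z} Zilber showed that a one-dimensional irreducible analytic Zariski structure $\M$ is a quasiminimal pregeometry structure. He left three problems: to find a classification theory for the class, to prove that $\C_{\exp}$ is analytic Zariski if it satisfies the axioms of pseudo-exponentiation \cite{Zp}, and to decide whether a one-dimensional irreducible presmooth analytic group is abelian.

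We address all three under the assumptions of \cite[\S2]{Z}: the language is countable, and $M$ is irreducible of dimension one. Our results are as follows.

\medskip

(1) {\em If $\M$ is not locally modular then, outside a countable set, it maps with countable fibres to a pure algebraically closed field. The map turns the pregeometry of $\M$ into algebraic dependence, and takes irreducible closed sets to dense subsets of algebraic varieties of the same dimension} (Theorem~\ref{main}).

(2) {\em If $\M$ expands a field, then all but countably many fibres of a definable function $M\to M$ are finite. So $\M$ cannot expand $\C_{\exp},$ a pseudo-exponential field, or the complex field with a transcendental meromorphic function} (Theorem~\ref{field}).

(3) {\em If $\M$ expands a group, the group is abelian. If moreover $\M$ is not locally modular, the group is an extension of a one-dimensional algebraic group by a countable group} (Theorem~\ref{group}).

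\medskip

Thus, after localisation, the geometry of $\M$ is trivial, projective, or that of an algebraically closed field.

The closest earlier work concerns the Zariski-like structures of Hyttinen and Kangas \cite{HK}, whose axioms are different and include a dimension theorem. Kangas \cite{Ka} showed that such a structure, if not locally modular, interprets an algebraically closed field or a non-classical group in the sense of \cite{HLS}. Both \cite{HK} and \cite{Ka} suggest that their structures might resemble covers. Statement (1) is a result of that kind.

The proof has three steps. First we use a two-parameter family of curves to show that the closure of a type has the same dimension as the type, which leaves no room for a Hrushovski predimension. Next we derive a dimension theorem at generic points from the addition formula for fibres. Finally we show that a pencil of curves through a generic point is a Noetherian Zariski geometry, and apply \cite{HZ}. The last step follows the idea of the classical proof of Chow's theorem: a relation between members of the pencil gives a cone, and only finitely many components of an analytic set pass through the vertex. Our use of specialisations is modelled on \cite{HZ}.

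\section{Analytic Zariski structures and loci}

Throughout, $\M=(M,L)$ is an analytic $L$-Zariski structure in the sense of \cite{Z}, with $L$ countable, $M$ irreducible and $\dim M=1.$

\subsection{Axioms}
The closed subsets of $M^n$ are the intersections of sets defined by positive quantifier-free formulas with parameters. Maps built from coordinate projections and constants are continuous. A {\bf projective} set is a finite union of projections of locally closed sets. Every nonempty projective set has a dimension, and we use the following properties.

\begin{itemize}
\item[(DP)] The dimension is $0$ exactly for countable sets.
\item[(CU)] If a projective set is a countable union of projective sets, its dimension is the maximum of theirs.
\item[(CD)] Every locally closed set is a countable union of irreducible locally closed sets. (This follows from (AS) and (CC) of \cite{Z}.)
\end{itemize}
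For $S$ irreducible and locally closed:
\begin{itemize}
\item[(SI)] Proper closed subsets of $S$ have smaller dimension.
\item[(WP)] If $F$ is locally closed, $\pr F\subseteq S$ and $\dim\pr F=\dim S,$ then $\pr F$ contains a nonempty open subset of $S.$
\item[(AF)] The least dimension of a fibre of $S\to\pr S$ is $\dim S-\dim\pr S.$
\item[(FC)] This least value is attained at every point of some nonempty relatively open subset of $\pr S.$
\end{itemize}

A closed set is {\bf analytic} if, in some neighbourhood of each of its points, it is a finite union of relatively closed irreducible sets. In particular, irreducible closed sets are analytic. By the axiom (INT) and \cite[1.6, 1.8]{Z}, finite intersections, products and fibres of analytic sets are analytic.

Let $S$ be analytic and $o\in S.$ Taking closures of the local pieces, we see that there are finitely many maximal irreducible closed subsets of $S$ through $o,$ and that every irreducible closed subset of $S$ through $o$ lies in one of them. We call them the {\bf components of $S$ at $o$}.

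\subsection{Fact}\label{fact}
After naming countably many constants, there is an $\Aut(\M)$-invariant pregeometry $\cl$ on $M,$ with dimension function $\dd,$ such that:
\begin{itemize}
\item[(i)] the closure of a countable set is countable;
\item[(ii)] if $A=\cl(A)$ is countable, then two tuples which satisfy the same existential formulas over $A$ are conjugate under $\Aut(\M/A),$ and so are any two $n$-tuples of dimension $n$ over $A;$
\item[(iii)] every tuple $a$ extends to a tuple lying in an $\Aut(\M)$-invariant locally closed set of dimension $\dd(a).$
\end{itemize}

Part (iii) is the definition of $\dd$ in \cite[2.3]{Z}. Parts (i) and (ii) are \cite[2.16, 2.17]{Z}, combined with the homogeneity of quasiminimal pregeometry structures proved in \cite{Ki} and \cite{BHHKK}.

\subsection{Notation}
A {\bf base} is a countable $\cl$-closed set of infinite dimension. Unless stated otherwise, the letters $A,B$ denote bases. We put $A\gen c=\cl(A\cup c),$ and write $a\equiv_A a'$ if $a$ and $a'$ are conjugate under $\Aut(\M/A).$ A set is {\bf $A$-invariant} if this group preserves it. An $n$-tuple is {\bf free} over $A$ if it has dimension $n$ over $A.$ A tuple $a$ is {\bf independent} from $C$ over $A$ if $\dd(a/AC)=\dd(a/A).$

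By \ref{fact}, every tuple has a conjugate over $A$ which is independent from a given countable set. Also, $\Aut(\M/A)$ has countably many orbits on $M^n$ and fixes no point outside $A.$

\subsection{Lemma}\label{stat}
Let $A\subseteq B.$ If $a\equiv_A a'$ and both are independent from $B$ over $A,$ then $a\equiv_B a'.$

\pf Conjugating $a'$ over $B,$ we may assume that $aa'$ is independent from $B$ over $A.$ Let $b$ be a tuple in $B.$ Choose a finite $c\subset A$ with $\dd(aa'b/c)=\dd(aa'b/A).$ A basis of $b$ over $c$ is free over $caa'.$ Since $A$ has infinite dimension, some automorphism fixing $caa'$ moves this basis into $A,$ and so moves $b$ into $A.$ Hence $ab$ and $a'b$ satisfy the same formulas. Apply \ref{fact}(ii). \qed

\subsection{Lemma}\label{dim}
Every locally closed set $S$ is invariant over some base. If $S\neq\emptyset$ is invariant over a countable $\cl$-closed set $A,$ then
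$$\dim S=\max\{\dd(s/A):\ s\in S\}.$$

\pf Every open cover of a locally closed set has a countable subcover. Indeed, by (CD) we may assume that the set is irreducible. Then one member of the cover leaves a remainder of smaller dimension, and we use induction. Applying this to the complement of a closed set, we see that the closed set is defined by countably many formulas. The first statement follows.

The maximum does not change when $A$ is enlarged. We prove the formula by induction on $\dim S,$ and by (CD) and (CU) we may assume that $S$ is irreducible. If $\dim S=0$ then $S$ is a point, by (SI). Otherwise some coordinate is not constant on $S.$ Its fibres have smaller dimension, so by (CU) and (DP) its image is uncountable and of dimension $1.$ By (AF), every nonempty fibre has dimension exactly $\dim S-1.$ Some of them lie over points outside $A,$ so the formula for the fibres gives the formula for $S.$ \qed

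\subsection{Definition}
A point $s$ of an $A$-invariant irreducible closed set $S$ is {\bf generic} over $A$ if $\dd(s/A)=\dim S.$ The {\bf locus} $\loc(a/A)$ is the topological closure of the orbit of $a$ under $\Aut(\M/A).$ We say that $a$ {\bf specialises} to $b$ over $A,$ and write $a\to_A b,$ if $b\in\loc(a/A).$

\subsection{Lemma}\label{loci}
\begin{itemize}
\item[(i)] The generic points over $A$ of an $A$-invariant irreducible closed set $S$ form a single orbit, which is dense in $S.$
\item[(ii)] Every locus is irreducible. If $a$ is independent from $B\supseteq A$ over $A,$ then $\loc(a/B)=\loc(a/A).$
\item[(iii)] For every $a$ there is a tuple $h$ in $A\gen a$ with $\dim\loc(ah/A)=\dd(a/A).$
\end{itemize}

\pf (i) The orbit of a generic point $s$ is dense by \ref{dim} and (SI). Suppose that $s$ satisfies an existential formula over $A.$ Then there is an $A$-invariant locally closed $F$ with $s\in\pr F\subseteq S,$ such that the formula holds on $\pr F.$ Write $F=\bigcup F_i$ as in (CD), with all $F_i$ invariant over some $B\supseteq A.$ A conjugate of $s$ which is generic over $B$ lies in some $\pr F_i,$ and the fibre over it has dimension at most $\dim F_i-\dim S.$ So $\dim\pr F=\dim S$ by (AF). By (WP), $\pr F$ meets every dense orbit in $S,$ and so contains all generic points. Apply \ref{fact}(ii).

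(ii), (iii). Take a finite $c\subset A$ with $\dd(a/c)=\dd(a/A).$ Apply \ref{fact}(iii) to $ca$ and pass to the fibre over $c.$ By \ref{dim} we get $h$ in $A\gen a$ and an $A$-invariant locally closed set $T\ni ah$ of dimension $\dd(a/A).$ As projections are continuous, it suffices to treat $ah,$ which we rename $a.$

Write $T$ as in (CD), with all pieces invariant over some $B'\supseteq A.$ A conjugate of $a$ independent from $B'$ lies in one of the pieces, and is generic in its closure $S.$ By \ref{stat}, every conjugate independent from $B'$ lies in $S.$ If $\sigma\in\Aut(\M/A),$ then a conjugate independent from $B'\cup\sigma B'$ is generic both in $S$ and in $\sigma S,$ so $S=\sigma S.$ Thus $S$ is $A$-invariant and $a$ is generic in it. Now use (i). \qed

\subsection{Remark}\label{rules}
We use the following rules without further mention. The relation $\to_A$ is transitive. It is preserved by deleting, permuting or repeating coordinates, and by replacing either side by a conjugate over $A.$ If $A\subseteq B,$ $a\to_B b$ and $c$ is a tuple in $B,$ then $ac\to_A bc.$ From this and \ref{loci}(ii) it follows that
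$$\loc(ac/A)=\loc(a/A)\times\loc(c/A)$$
whenever $a$ is independent from $c$ over $A.$

\section{Predimension and specialisations}

\subsection{Definition}
We call $\M$ {\bf locally modular} if the localisation of $\cl$ at some base is modular. This then holds at every larger base.

Let $e$ be a tuple and $p\in M^2.$ Let $q$ be a conjugate of $p$ over $A\gen e$ which is independent from $p$ over $A\gen e.$ The pair $(e,p)$ is {\bf ample} over $A$ if $\dd(p/Ae)=1$ and $\dd(pq/A)=4.$ By \ref{stat} the choice of $q$ does not matter.

\subsection{Lemma}\label{ample}
The localisation at $A$ is modular if and only if there is no ample pair over $A.$

\pf Suppose that $(e,p)$ is ample. An element of $A\gen p\cap A\gen e$ also lies in $A\gen q,$ hence in $A.$ So modularity fails.

Conversely, suppose that modularity fails. By the usual criterion there are $e$ and a free pair $p,$ with both coordinates outside $A\gen e,$ such that $\dd(p/Ae)=1$ and $A\gen p\cap A\gen e=A.$ Let $q=(x,y)$ be as in the definition, and suppose that $\dd(q/Ap)=1.$ Take a finite $c\subset A$ with $\dd(epq/c)=\dd(epq/A).$ Then
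$$x\notin\cl(cep),\qquad y\in\cl(cex)\cap\cl(cpx),\qquad y\notin\cl(cx).$$
Some automorphism fixing $cep$ moves $x$ into $A.$ The image of $y$ then lies in $A\gen e\cap A\gen p.$ It is not in $A,$ because $p$ is free over $A.$ This contradiction shows that $(e,p)$ is ample. \qed

\subsection{Assumption}
Until the end of Section~\ref{class}, $\M$ is not locally modular.

\subsection{Theorem}\label{collapse}
For every tuple $a$ and every base $A,$
$$\dim\loc(a/A)=\dd(a/A).$$

\pf Suppose not. Project to a set of coordinates which is a basis for a generic point of $\loc(a/A).$ We obtain an $n$-tuple which is not free and has locus $M^n.$ Choose such a tuple $a=(u,x),$ $x\in M,$ with $n$ minimal. Then $n\ge2$ and every proper subtuple is free. Let $b=(v,y)$ be a conjugate of $a$ independent from $a.$ The orbit of $ab$ is dense in $M^{2n}.$ We construct a projection whose fibre dimension jumps over this orbit.

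The pair $p=(x,y)$ is free. So there is $e$ such that $(e,p)$ is ample over $A,$ and we take $e$ independent from $ab$ over $A\gen p.$ Put $m=\dd(e/A).$ Then $\dd(e/Aab)=m-1.$ By \ref{loci}(iii) there are a tuple $h,$ and a tuple $w$ extending $abe,$ such that
$$\dim\loc(eph/A)=m+1,\qquad \dim\loc(w/A)=2n+m-3.$$
Let $qh',$ with $q=(x',y'),$ be a conjugate of $ph$ over $A\gen e$ which is independent from $w$ over $A\gen e.$ Put
$$S=\loc(wqh'/A).$$
The fibre of $S$ over $w$ is contained in the fibre of $\loc(eph/A)$ over $e,$ which has dimension $1$ by \ref{dim}. So (AF) gives $\dim S\le 2n+m-2.$

Now project $S$ to $M^{2n},$ using the coordinates occupied by $(u,x',v,y').$ The tuple $eq$ is independent from $ab$ over $A\gen p,$ so $\dd(q/Aab)=\dd(q/Ap)=2.$ Hence $(u,x',v,y')$ is free, and the fibre over it has dimension at most $m-2.$

On the other hand, $qh'\to_{A\gen w}ph$ by \ref{loci}(ii), so $wph\in S.$ This point projects to $ab,$ and so the fibre over $ab$ has dimension at least $\dd(e/Aab)=m-1.$ The same holds over every point of the dense orbit of $ab.$ This contradicts (FC). \qed

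\subsection{Corollary}\label{drop}
If $a\to_A b$ then $\dd(b/A)\le\dd(a/A).$ If equality holds then $a\equiv_A b.$

\pf Combine \ref{collapse}, \ref{dim} and \ref{loci}(i). \qed

\subsection{Proposition}\label{finite}
Let $b$ be a tuple and $C$ an $A\gen b$-invariant irreducible closed set. Then every point lies on only finitely many conjugates of $C$ under $\Aut(\M/A\cup b).$

\pf Let $q$ be generic in $C$ over $A\gen b,$ and let $F$ be the fibre of $\loc(bq/A)$ over $b.$ The set $F$ is analytic and contains all the conjugates of $C.$ By \ref{collapse} and \ref{dim}, $\dim F=\dim C.$ So by (SI) each conjugate through a point $o$ is a component of $F$ at $o.$ \qed

\subsection{Lemma}\label{fibre}
Suppose that $(c,x)\to_A(c',y).$ Then there is $x'$ with
$$(c,x)\to_A(c',x'),\qquad x'\to_{A\gen{c'}}y,\qquad \dd(x'/Ac')\ge\dd(x/Ac).$$
If $c\equiv_A c',$ then $(c,x)\equiv_A(c',x').$

\pf Let $S=\loc(cx/A)$ and let $F$ be the analytic set of points of $S$ above $c'.$ Choose an open $V\ni(c',y)$ such that $F\cap V$ is a finite union of irreducible relatively closed sets, all containing $(c',y).$ The irreducible set $S\cap V$ has dimension $\dd(cx/A)$ and projects into $\loc(c/A),$ which has dimension $\dd(c/A).$ By (AF), $\dim(F\cap V)\ge\dd(x/Ac).$ So some component of $F$ at $(c',y)$ has at least this dimension. Let $(c',x')$ be generic in it over a base containing $A\gen{c'}.$ The last statement follows from \ref{drop}. \qed

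\subsection{Lemma}\label{lift}
Let $A\subseteq B$ and $a\to_B b.$ Suppose that $a^0\equiv_A b^0$ for corresponding subtuples of $a$ and $b.$ Then for every tuple $d$ there is $d^*$ with
$$a^0d^*\equiv_A b^0d\qquad\text{and}\qquad ad^*\to_B bd.$$

\pf Choose a finite $\beta\subset B$ such that $a$ is independent from $B$ over $A\gen\beta.$ A solution $d^*$ over $A\gen\beta$ can be moved, fixing $a,$ so that $ad^*$ is independent from $B$ over $A\gen\beta.$ By \ref{loci}(ii) we may therefore assume that $B=A\gen\beta.$

Let $\alpha\equiv_B a$ be independent from $a$ over $B.$ Then $\beta\alpha a\to_A\beta\alpha b.$ Apply \ref{fibre} with $c=a^0$ and $c'=b^0.$ We get a tuple $\beta'\alpha'a'\equiv_A\beta\alpha a,$ with $b^0$ in the place of $a^0,$ which specialises to $\beta\alpha b$ over $A\gen{b^0}.$ Take it independent from $d$ over $A\gen{b^0}.$ Then
$$\beta'\alpha'a'd\to_A\beta\alpha bd.$$
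Apply \ref{fibre} again, with $c=\beta'\alpha'$ and $c'=\beta\alpha.$ We get $a''d''\to_B bd$ with $\beta\alpha a''d''\equiv_A\beta'\alpha'a'd.$ In particular $\beta\alpha a''\equiv_A\beta\alpha a.$ Since $a\equiv_{A\gen\beta}\alpha,$ it follows that $a''\equiv_B\alpha\equiv_B a.$ Let $d^*$ be the image of $d''$ under an automorphism over $B$ which takes $a''$ to $a.$ \qed

\medskip

The next statement replaces presmoothness. To prove it we present the diagonal of $M^2$ as a fibre.

\subsection{Proposition}\label{dimthm}
There is a base $A_0$ with the following property. If $B\supseteq A_0,$ $a\to_B b$ and $b_1=b_2\notin A_0,$ then there is $c$ with
$$a\to_B c\to_B b,\qquad c_1=c_2,\qquad \dd(c/B)\ge\dd(a/B)-1.$$

\pf Take an ample pair $(e,p)$ over any base, and add the coordinates of $e$ to the base one at a time, stopping just before the dimension of $p$ drops. This gives a base $A_0$ and a triple of dimension $2$ over $A_0$ in which every pair is free. Call its conjugates over $A_0$ {\em triangles}.

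Take $g\notin B\gen{ab},$ so that $ag\to_B bg,$ and a triangle $(b_1,g,z).$ A pair which specialises to a free pair is free. So we can apply \ref{lift}, first with $b^0=(b_1,g)$ and $d=z,$ then with $b^0=(b_2,z)$ and $d=g.$ We obtain
$$(a,z^*,g,g^*)\to_B(b,z,g,g),$$
where $(a_1,g,z^*)$ and $(a_2,g^*,z^*)$ are triangles. By \ref{fibre}, applied to the last two coordinates, this specialisation factors through a tuple $(c,z',g,g)$ with
$$\dd(cz'/Bg)\ge\dd(a/Bgg^*)\ge\dd(a/B)-1.$$
Both $(c_1,g,z')$ and $(c_2,g,z')$ lie between triangles in the order of specialisation, so they are triangles by \ref{drop}. Hence $(c_1,c_2,g,z')$ has dimension $2$ over $A_0.$ By \ref{drop} it is conjugate to $(b_1,b_2,g,z),$ and so $c_1=c_2.$ Finally $z'\in B\gen{cg},$ so $\dd(c/B)\ge\dd(cz'/Bg).$ \qed

\section{The Zariski geometry of a pencil}

\subsection{The pencil}\label{pencil}
Let $(e,p)$ be ample over $A_0,$ with $q$ as in the definition. Add the coordinates of $e$ to $A_0\gen p$ one at a time, stopping just before the dimension of $q$ drops. We obtain a base $A\supseteq A_0\gen p$ and an element $t\notin A$ with
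$$\dd(q/A)=2,\qquad \dd(q/At)=1,\qquad t\in A\gen q.$$
By \ref{loci}(ii) the curve $C=\loc(q/A\gen t)$ equals $\loc(q/A_0\gen e),$ so it contains $p.$ We fix $A$ until the end of Section~\ref{class}, and all bases will contain it.

Let $q'$ be generic in $C$ over $A\gen q.$ Put
$$x=(q,q'),\qquad X=\loc(x/A),\qquad G_x=C\times C,\qquad o=(p,p).$$
Then $\dim X=3$ and $o\in G_x\subseteq X.$ The surface $G_x$ is determined by $x,$ since $C=\loc(q'/A\gen q).$ So $G_x$ is defined, equivariantly, for every generic point $x$ of $X.$ Here and below, generic points of $X$ are taken over $A.$

Let $(x,x')$ be generic in $G_x\times G_x$ over $A\gen t,$ and put $E=\loc(xx'/A).$ Then $\dim E=5$ and $G_{x'}=G_x.$ The relation $E$ is symmetric. It contains $G_x\times G_x,$ and hence the diagonal $\Delta$ of $X.$

\subsection{Definition}
Fix a coordinate projection $u:X\to M^3$ such that $u(x)$ is free for generic $x.$ A point $y\in X$ is {\bf regular} if any $y^1,y^2\in X$ with $u(y^1)=u(y^2)$ and $(y^1,y^2)\to_A(y,y)$ are equal. It is {\bf admissible} if it is regular, $y\to_A o$ and $\dd(y/A)\ge2.$ A point of $X^n$ is admissible if its $n$ entries are.

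\subsection{Lemma}\label{adm}
\begin{itemize}
\item[(i)] Generic points of $X$ are admissible. A point of $X$ which specialises to an admissible point is admissible.
\item[(ii)] There are finitely many $A$-invariant irreducible surfaces $H_j$ such that any non-admissible $y\in X$ with $y\to_A o$ and $\dd(y/A)\ge2$ is generic in some $H_j.$ Their generic points are not admissible.
\item[(iii)] If $y$ is admissible and $(y,y')\in E,$ then $\dd(y'/Ay)\le2.$
\item[(iv)] Suppose that $(y^1,y^2,c)\to_B(z,z,d),$ where $y^1,y^2\in X$ and $z$ is admissible. Then this specialisation factors through a tuple $(y,y,c')$ with $\dd(yc'/B)\ge\dd(y^1y^2c/B)-3.$
\end{itemize}

\pf (i) If $y$ is generic and $y^1,y^2$ are as in the definition, then both are generic and $\dd(y^1y^2/A)=3.$ So $y^1=y^2$ by \ref{drop}. The second statement follows from \ref{drop} and transitivity.

(ii) The set $W=\{(y^1,y^2)\in X^2: u(y^1)=u(y^2)\}$ is analytic. By (i), a component of $W$ at $(o,o)$ which contains $\Delta$ equals $\Delta.$ So each other component $W'$ meets $\Delta$ in an analytic set of dimension at most $2.$ Let $y$ be as in the statement, and let $(y^1,y^2)$ witness that $y$ is not regular. The locus of $(y^1,y^2)$ contains $(o,o),$ so it lies in some $W'\ne\Delta.$ Then $\loc(yy/A)$ is a component of $W'\cap\Delta$ at $(o,o).$ This leaves finitely many possibilities for $\loc(y/A),$ and we take these as the $H_j.$

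(iii) Either $\dd(y/A)=3,$ or $\dd(y/A)=2$ and $(y,y')$ is not generic in $E.$

(iv) The coordinates of $z$ are outside $A_0,$ since they specialise to those of $p.$ Apply \ref{dimthm} three times to obtain equal images under $u,$ and use the regularity of $z.$ \qed

\medskip

For admissible $y,y'$ write $y\sim y'$ if $(y,y')\in E.$

\subsection{Lemma}\label{sat}
\begin{itemize}
\item[(i)] Suppose that $y\in X,$ $(y,c)\to_B(z,d)$ and $z\sim z'.$ Then there is $y'\sim y$ with $\dd(y'/Byc)=2$ and $(y,c,y')\to_B(z,d,z').$
\item[(ii)] The relation $\sim$ is an equivalence relation on admissible points. If $x\sim x'$ are generic in $X,$ then $G_x=G_{x'}.$
\item[(iii)] A class containing no generic point of $X$ contains all generic points of some $A$-invariant irreducible surface through $o.$
\end{itemize}

\pf (i) A generic point of $\loc(yc/B)\times E$ specialises to $(z,d,z,z').$ By \ref{adm}(iv) this factors through a tuple $(y^*,c^*,y^*,y')$ of dimension at least $\dd(yc/B)+2$ over $B.$ The points $y^*$ and $y'$ are admissible, and $\dd(y'/By^*)\le2.$ So $\dd(y'/By^*c^*)=2,$ and $y^*c^*\equiv_B yc$ by \ref{drop}. Conjugate $y^*c^*$ to $yc.$

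(ii) Suppose that $z_0\sim z\sim z'.$ A generic point $(x,x_0)$ of $E$ specialises to $(z,z_0).$ By (i) we get $(x,x_0,x')\to_A(z,z_0,z')$ with $(x,x')$ generic in $E.$ Then $x_0,x'\in G_x,$ so $(x_0,x')\in E$ and hence $z_0\sim z'.$

Let $x\sim x'$ be generic in $X,$ and let $y$ be generic in $G_x$ over $A\gen{xx'}.$ Then $x'\sim y$ and $\dd(x'y/A)=5,$ so $y\in G_{x'}.$ Hence $G_x=G_{x'}.$

(iii) Let $y$ lie in such a class and put $G=\loc(y/A).$ Since $(y,y)\in E,$ Lemma~\ref{fibre} gives $y'$ with $(y,y')\in E,$ $y'\to_A y$ and $\dd(y'/Ay)\ge2.$ Then $y'\sim y,$ so $y'$ is not generic in $X.$ Therefore $y$ and $y'$ are independent generic points of $G,$ and $G\times G\subseteq E.$ \qed

\subsection{Definition}\label{D}
Let $D$ be the set of $\sim$-classes, and write $\pi y$ for the class of $y.$ If $a\in D$ contains a generic point $x$ of $X,$ put $G_a=G_x.$ Otherwise choose a surface $G_a$ as in \ref{sat}(iii). The group $\Aut(\M/A)$ acts on $D,$ and $\sigma G_a=G_{\sigma a}.$ For $a\in D^n$ put $G_a=\prod G_{a_i}.$

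There is a least base $B\gen a\supseteq B$ over which $G_a$ is invariant. Indeed, the surface $G_x$ of \ref{pencil} is invariant over $A\gen t.$ If it is invariant over $B,$ then a generic point $x'$ of $G_x$ over $B\gen t$ is independent from $t$ over $B,$ while $t\in A\gen{x'};$ so $t\in B.$ Thus each $a_i$ of the first kind contributes one element to the base, and the others contribute nothing. Let $\dd(a/B)$ be the dimension of $B\gen a$ over $B.$

A {\bf lift} $\hat a$ of $a$ over $B$ is a generic point of $G_a$ over $B\gen a.$ Lifts are admissible and conjugate to each other, and
$$\pi\hat a=a,\qquad \dd(\hat a/B)=\dd(a/B)+2n.$$
For a closed set $Z\subseteq X^n$ put $Z^\flat=\{b\in D^n: G_b\subseteq Z\}.$ Define
$$\loc(a/B)=\loc(\hat a/B)^\flat,$$
and write $a\to_B b$ if $b$ lies in this set. Equivalently, $\hat a\to_B\hat b.$ A subset of $D^n$ is {\bf closed} if it is a finite union of such loci, over arbitrary bases.

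Corollary~\ref{drop} carries over to $D$ by taking lifts. Given $B'\supseteq B,$ we can conjugate $\hat a$ over $B$ to be independent from $B'.$ So a locus over $B$ is also a locus over $B',$ with the same value of $\dd.$ For the same reason, a $B$-invariant closed set containing $a$ contains $\loc(a/B).$

\subsection{Lemma}\label{quot}
Let $y\in X^n.$
\begin{itemize}
\item[(i)] If each entry of $y$ specialises to a lift of an element of $D,$ then $y$ is admissible and $y\in G_{\pi y}.$
\item[(ii)] If $y\to_B z$ and $z$ is admissible, then $\pi y\to_B\pi z.$
\end{itemize}

\pf (i) Assume that $n=1$ and $y\to_A\hat b.$ If $y$ is generic in $X,$ then $y\in G_y=G_{\pi y}.$ Otherwise $\hat b$ is not generic either, and $y\equiv_A\hat b.$ Then $y$ is a generic point of the $A$-invariant surface $G_b,$ and $\pi y=b.$

(ii) Put $a=\pi y$ and $b=\pi z.$ Applying \ref{sat}(i) to each entry in turn, we find $y'$ with $\pi y'=a$ and $y'\to_B\hat b.$ By (i), $y'\in G_a\subseteq\loc(\hat a/B).$ \qed

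\subsection{Lemma}\label{flat}
If $Z\subseteq X^n$ is analytic, then $Z^\flat$ is closed.

\pf Put $m=n+1$ and consider the analytic set
$$W=\{(y^1,\ldots,y^m)\in Z^m:\ (y^1_i,y^j_i)\in E\ \text{ for all } i,j\}.$$
For $b\in Z^\flat$ the set $G_b^m$ is an irreducible subset of $W$ through $(o,\ldots,o).$ So it lies in one of the finitely many components of $W$ at this point. Choose $B$ over which $Z$ and these components are invariant.

Let $Y$ be a component containing some $G_b^m,$ and let $(y^1,\ldots,y^m)$ be generic in $Y$ over $B.$ By \ref{quot} the $y^j$ have a common image $c\in D^n,$ they lie in $G_c,$ and $c\to_B b$ for every $b$ with $G_b^m\subseteq Y.$ If $G_c\not\subseteq Z,$ then $\dim(G_c\cap Z)\le2n-1,$ and so
$$2nm=\dim G_b^m\le\dim Y\le\dd(c/B)+m(2n-1)\le2nm-1.$$
Hence $G_c\subseteq Z$ and $\loc(c/B)\subseteq Z^\flat.$ Thus $Z^\flat$ is the union of these finitely many loci. \qed

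\medskip

Recall from \cite{HZ} that a {\bf Zariski geometry} is an infinite set $D$ with a Noetherian topology on each $D^n$ such that:
\begin{itemize}
\item[(Z0)] diagonals are closed, and maps built from projections and constants are continuous;
\item[(Z1)] the projection of an irreducible closed set contains a nonempty open subset of its closure;
\item[(Z2)] $D$ is irreducible, and for a closed $F\subseteq D^n\times D$ the fibres $F(b)\ne D$ have bounded finite size;
\item[(Z3)] $\dim D^n\le n,$ and for an irreducible closed $U$ every component of the intersection of $U$ with a diagonal $x_i=x_j$ has dimension at least $\dim U-1.$
\end{itemize}
Here $\dim$ is Krull dimension.

\subsection{Theorem}\label{zar}
With the closed sets of \ref{D}, $D$ is a Zariski geometry. Its irreducible closed sets are the loci, and $\dim\loc(a/B)=\dd(a/B).$

\pf We have $D^n=(X^n)^\flat$ and $Z_1^\flat\cap Z_2^\flat=(Z_1\cap Z_2)^\flat.$ So by \ref{flat} finite intersections of closed sets are closed. Passing to a common base, we see that a locus covered by finitely many loci lies in one of them, and that a proper sublocus has a smaller value of $\dd.$ So the closed sets satisfy the descending chain condition, and the irreducible ones are the loci. If $\dd(a_i/B)=1,$ then $\loc(a/B\gen{a_i})$ is a sublocus of $\loc(a/B)$ for which $\dd$ is smaller by exactly one. This gives the formula for the dimension. The loci in $D$ are the points and $D$ itself, so $D$ is irreducible and infinite.

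\medskip

Claim 1. (Z0) holds.

The diagonal of $D^2$ is $E^\flat,$ and $Z^\flat\times D=(Z\times X)^\flat.$ So a map $\psi:D^n\to D^m$ built from projections and constants has a closed graph. By \ref{quot}(ii), $\psi$ preserves $\to_B$ if $B$ contains representatives of the constants. Let $F\subseteq D^m$ be closed. For large $B,$ the part of the graph above $F$ is a finite union of loci $\loc(c,\psi(c)/B).$ Then $\psi^{-1}F$ is the union of the loci $\loc(c/B).$

\medskip

Claim 2. (Z3) holds.

Let $a\to_B b$ in $D^n$ and $b_1=b_2.$ Let $z$ be obtained from $\hat b$ by replacing its second entry by its first. Then $z\in G_b,$ so $\hat a\to_B z.$ By \ref{adm}(iv) there is $y$ with $\hat a\to_B y\to_B z,$ $y_1=y_2$ and $\dd(y/B)\ge\dd(a/B)+2n-3.$ Put $c=\pi y.$ By \ref{quot}, $a\to_B c\to_B b$ and $y\in G_c.$ Since $y_1=y_2,$ we have $c_1=c_2$ and $\dd(y/B)\le\dd(c/B)+2(n-1).$ Hence $\dd(c/B)\ge\dd(a/B)-1.$ The claim follows by choosing $B$ and $b$ so that $\loc(b/B)$ is a given component.

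\medskip

Claim 3. Let $U=\loc(ae/B)$ and let $F$ be a proper closed subset of $U.$ Then the projection of $U\setminus F$ contains a nonempty open subset of $\loc(a/B).$ In particular (Z1) holds.

We may assume that $F$ is a union of loci over $B.$ Adding to $B$ a maximal set of coordinates of $e$ which is free over $B\gen a,$ we shrink $U$ without changing $\loc(a/B).$ So we may assume that $\dd(ae/B)=\dd(a/B).$ Proper closed subsets now project into proper closed subsets. We may therefore ignore $F$ and, by induction, assume that $e$ is a single element.

Put $Z=\loc(\hat a\hat e/B).$ Since $o\in G_e,$ we have $(\hat a,o)\in Z.$ Let $b\in\loc(a/B).$ Then $(\hat b,o)\in Z,$ and by \ref{fibre} there is $w\in X$ with
$$(\hat b,w)\in Z,\qquad w\to_A o,\qquad \dd(w/B\hat b)\ge2.$$
If $w$ is admissible, then $(b,\pi w)\in U$ by \ref{quot}(ii). Otherwise, by \ref{adm}(ii), $w$ is generic over $B\gen{\hat b}$ in some $H_j,$ and so $G_b\times H_j\subseteq Z.$

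For each $j$ fix $w_j$ generic in $H_j$ over $B\gen{\hat a},$ and let $Z_j$ be the fibre of $Z$ over $w_j.$ We have shown that every $b\in\loc(a/B)$ outside the closed set $\bigcup Z_j^\flat$ lies in the projection of $U.$ It remains to check that $a\notin Z_j^\flat.$ If $(\hat a,w_j)$ were in $Z,$ it would be generic there. Then $w_j$ would be conjugate to the admissible point $\hat e,$ which is impossible.

\medskip

Claim 4. (Z2) holds.

By Claim 3 and induction on dimension, projections of constructible sets are constructible. So the sets $Y_r=\{b: F(b)\ne D,\ |F(b)|\ge r\}$ form a descending chain of constructible sets. Suppose that all are nonempty. Their closures stabilise. Write a component of the limit as $\loc(b/B),$ where each $Y_r$ is a Boolean combination of loci over $B.$ Every $Y_r$ is dense in this component, so contains $b.$ Then $F(b)$ is an infinite proper closed subset of $D,$ a contradiction. \qed

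\section{The classification theorem}\label{class}

\subsection{Theorem (Hrushovski and Zilber)}\label{HZ}
Let $D$ be a Zariski geometry, with a predicate for each closed set. Then $D$ is strongly minimal, its definable sets are the constructible sets, and Morley rank equals dimension. If $D$ is not locally modular, there are an algebraically closed field $K$ and a surjection $\phi:D\to{\bf P}^1(K)$ with the following properties. On every Cartesian power $\phi$ takes constructible sets to constructible sets, and outside a finite subset of $D$ it induces continuous maps on all Cartesian powers.

\medskip

See \cite[\S2 and Theorem B]{HZ}, where the geometries that are not locally modular are called ample.

\subsection{Lemma}
The geometry $D$ of \ref{zar} is not locally modular.

\pf Consider the reduct of $D$ to the loci over $A.$ Let $a\in D^n$ and $e\in D.$ If $\dd(ae/A)=\dd(a/A),$ then by \ref{drop} the fibre of $\loc(ae/A)$ over $a$ is a proper closed subset of $D,$ so $e$ is algebraic over $a.$ Otherwise $e$ has infinitely many conjugates over $A\gen a,$ so it is not algebraic over $a.$ Moreover, for every $t\in M\setminus A$ there is $e\in D$ with $A\gen e=A\gen t.$ Thus the geometry of the reduct is that of $\M$ localised at $A,$ and is not locally modular. But local modularity of strongly minimal sets passes to reducts \cite[Ch.~4, \S6]{Pi}. \qed

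\subsection{Theorem}\label{main}
Suppose that $\M$ is not locally modular. Then there is an algebraically closed field $K$ such that, for every sufficiently large base $B,$ there are a countable algebraically closed subfield $k$ and a surjection
$$f:M\setminus B\to K\setminus k$$
with countable fibres, satisfying the following.
\begin{itemize}
\item[(i)] For every tuple $x$ in $M\setminus B,$ $\ \dd(x/B)=\td(f(x)/k).$
\item[(ii)] The group $\Aut(\M/B)$ acts on $K$ by field automorphisms, compatibly with $f.$ It has the same orbits on each $K^n$ as $\Aut(K/k).$
\item[(iii)] If $S\subseteq M^n$ is irreducible and closed and meets $(M\setminus B)^n,$ then the Zariski closure of $f(S\cap(M\setminus B)^n)$ is an irreducible variety of dimension $\dim S.$
\end{itemize}

\pf Apply \ref{HZ} to $D,$ and include $\phi^{-1}(\infty)$ in the exceptional set. By continuity the fibres of $\phi$ are finite and preimages of constructible sets are constructible. So $\phi$ interprets $K$ in $D$ as a pure field, and preserves the dimension of constructible sets. Let $B$ be any base over which the closed sets used in this interpretation, and the exceptional points, are invariant. Then $\Aut(\M/B)$ acts on $K.$ For a base $B'\supseteq B$ let $k'$ be the fixed field of $\Aut(\M/B'),$ and write $k$ for this field when $B'=B.$

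\medskip

Claim. If $\phi(a)\in K^n,$ then $\td(\phi(a)/k')=\dd(a/B').$ Every tuple with the same field type as $\phi(a)$ over $k'$ is conjugate to it under $\Aut(\M/B').$

Put $U=\loc(a/B').$ The constructible set $\phi(U)$ is invariant, hence defined over $k'.$ So $\td(\phi(a)/k')\le\dim U.$ If $V$ is a variety over $k'$ containing $\phi(a),$ then the closure of $\phi^{-1}V$ is $B'$-invariant and so contains $U.$ This gives the reverse inequality. A tuple with the same field type is $\phi(a')$ for some $a'\in U.$ Then $\dd(a'/B')=\dd(a/B'),$ so $a'$ is conjugate to $a.$ The claim is proved.

\medskip

An element $a\in D$ with $\dd(a/B')=0$ is fixed by $\Aut(\M/B').$ There are countably many such elements, since their lifts lie in distinct orbits. So by the claim $k'$ is algebraically closed and countable.

Let $t\in M\setminus B$ and choose $a\in D$ with $A\gen a=A\gen t.$ All conjugates of $G_a$ contain $o.$ So by \ref{finite} the orbit of $a$ under $\Aut(\M/B\cup t)$ is a finite set $\{a_1,\ldots,a_r\}.$ The elements $\phi(a_j)$ are transcendental and interalgebraic over $k.$ Hence one of their elementary symmetric functions is outside $k,$ and is interalgebraic with $\phi(a).$ Call it $f(t).$ It is fixed by $\Aut(\M/B\cup t),$ so we can define $f(\sigma t)=\sigma f(t)$ for $\sigma\in\Aut(\M/B).$ The claim now gives (i) and (ii), and also their analogues over every $B'.$ By (i) the fibres of $f$ are countable, and by (ii) $f$ is surjective.

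To prove (iii), let $x$ be generic in $S$ over some $B'\supseteq B.$ Its coordinates are outside $B.$ Let $V$ be the algebraic locus of $f(x)$ over $k'.$ Then $\dim V=\dim S,$ and the image of $S$ contains all $k'$-generic points of $V.$ Let $y\in S\cap(M\setminus B)^n;$ we must show that $f(y)\in V.$

Let $d_i$ list representatives of the $r$ elements of $D$ from which $f(y_i)$ is computed. Since $x_i\equiv_B y_i,$ repeated use of \ref{lift} gives tuples $d_i^*$ with $x_id_i^*\equiv_B y_id_i$ and $d^*\to_{B'}d.$ By \ref{quot}(ii), $\pi d^*\to_{B'}\pi d.$ These tuples avoid the exceptional set. So, by continuity, every polynomial over $k'$ vanishing at $\phi(\pi d^*)$ vanishes at $\phi(\pi d).$ One polynomial map takes these two tuples to $f(x)$ and $f(y),$ and therefore $f(y)\in V.$ \qed

\section{Fields and groups}

We now drop the assumption that $\M$ is not locally modular. An operation on $M$ is called {\bf invariant} if its graph is invariant over some base. This includes definable operations and, by \ref{dim}, operations with a closed or projective graph.

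\subsection{Lemma}\label{aut}
Suppose that $\M$ is not locally modular and has an $A$-invariant group operation. Let $b$ be a tuple, and let $\alpha$ be a group automorphism with an $A\gen b$-invariant graph. Then $\alpha$ has finitely many conjugates under $\Aut(\M/A\cup b).$

\pf Put $B=A\gen b.$ Take a free pair $p$ over $B$ and put $c=\alpha(p_1)^{-1}p_2.$ For $x\notin B\gen p$ let
$$C_\alpha=\loc\big((x,\alpha(x)c)/B\gen p\big).$$
Since $p_1\notin B\gen c,$ the points $p$ and $(x,\alpha(x)c)$ are independent conjugates over $B\gen c.$ So $p\in C_\alpha$ by \ref{loci}(ii). The generic points of $C_\alpha$ determine $\alpha(xp_1^{-1})$ for all but countably many $x,$ so $C_\alpha$ determines $\alpha.$

Every conjugate of $\alpha$ is $B$-invariant. Composing with an automorphism over $B,$ we see that it is obtained from $\alpha$ by some $\sigma\in\Aut(\M/A\cup bp).$ The corresponding curve is $\sigma C_\alpha$ and contains $p.$ Apply \ref{finite}. \qed

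\subsection{Theorem}\label{field}
Suppose that $M$ has invariant field operations. Then all but countably many fibres of an invariant function $g:M\to M$ are finite. In particular, none of the following can be a structure on $M$ with invariant operations:
\begin{itemize}
\item[(i)] the complex exponential field $\C_{\exp};$
\item[(ii)] a pseudo-exponential field in the sense of \cite{Zp};
\item[(iii)] the complex field with a transcendental meromorphic function on $\C,$ such as a Weierstrass function.
\end{itemize}

\pf Let $A$ be any base over which the operations and $g$ are invariant. If $(s,c,x)$ is free over $A,$ then $e=(s,c)$ and $p=(x,sx+c)$ form an ample pair, since two points determine a line. So $\M$ is not locally modular.

Let $b\notin A$ and $g(s)=b.$ Then $s\notin A,$ and $s\in A\gen b$ by exchange. Any two points of the fibre are conjugate under an automorphism over $A,$ which must fix $b.$ Apply \ref{aut} to the additive group and multiplication by $s.$ It shows that the fibre is finite.

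In (i) and (ii), every fibre of $\exp$ over a nonzero point is infinite. In (iii), all but at most two values are taken infinitely often, by Picard's theorem. \qed

\subsection{Theorem}\label{group}
Suppose that $G$ is a group with universe $M$ and an invariant operation. Then $G$ is abelian. If $\M$ is not locally modular, there is a surjective homomorphism with countable kernel from $G$ to the group of $K$-points of a connected one-dimensional algebraic group, where $K$ is the field of \ref{main}.

\pf All bases below are taken so large that the operation is invariant. A proper $A$-invariant subgroup lies in $A,$ because $M\setminus A$ is one orbit and generates $G.$

Suppose that the centre $Z$ is proper. Let $c\notin Z,$ let $A$ be a base containing $c,$ and let $g\notin A.$ The centraliser $C(c)$ lies in $A,$ so the map $g\mapsto gcg^{-1}$ is not constant on $M\setminus A.$ Hence
\begin{equation}\label{conj}
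b=gcg^{-1}\notin A\qquad\text{and}\qquad g\in A\gen b.
\end{equation}
In particular the conjugacy class of $c$ has countable complement, so all non-central elements are conjugate.

Let $(g,h,x,x')$ be free over a base $B,$ and put $p=(x,gxh)$ and $q=(x',gx'h).$ The element $x'x^{-1}$ is not central, and $g(x'x^{-1})g^{-1}\in B\gen{pq}.$ By (\ref{conj}), applied over $B\gen{xx'},$ we have $g\in B\gen{pq}.$ So $\dd(pq/B)=4,$ and $\M$ is not locally modular.

Return to $c,g,b$ as in (\ref{conj}). For $z\in C(c),$ some automorphism over $A$ takes $g$ to $gz,$ and it fixes $b.$ Lemma~\ref{aut}, applied to conjugation by $g,$ shows that $C(c)/Z$ is finite. So $G/Z$ is an infinite periodic group in which all nontrivial elements are conjugate. As in Reineke's argument \cite{Re}, this is impossible. The nontrivial elements have a common prime order $\ell.$ If $\ell=2,$ the group is abelian and so has two elements. If $\ell$ is odd, no element of order $\ell$ can conjugate a nontrivial element to its inverse. Thus $G$ is abelian, and we write it additively.

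Suppose now that $\M$ is not locally modular, and take $B,k,f$ as in \ref{main}. For $(a,b,x)$ free over $B,$ the images under $f$ of
$$a,\quad b,\quad a+b,\quad x,\quad a+x,\quad a+b+x$$
form a group configuration in $K$ over $k.$ We use Hrushovski's group configuration theorem in the form \cite[Theorem 3.1]{BB}. It gives a connected algebraic group $H$ over $k$ and generic points $a',b'\in H(K)$ such that $a',$ $b'$ and their product are interalgebraic over $k$ with $f(a),$ $f(b)$ and $f(a+b)$ respectively. So $H$ is one-dimensional, hence commutative.

We finish with a stabiliser argument, as in \cite{Zg}. Let $P,Q,R\subseteq G\times H(K)$ be the orbits under $\Aut(\M/B)$ of $(a,a'),$ $(b,b')$ and their sum. Each has finite fibres of constant size over $M\setminus B.$ Let $\Gamma$ be the group of all $\delta$ such that $\delta+P$ and $P$ differ by a countable set.

The coordinates of $a'$ lie in $k$ or are values of $f$ on $B\gen a,$ and similarly for the other two points. So \ref{stat} applies to these orbits. It shows that for $\beta\in Q$ we have $\alpha+\beta\in R$ for all but countably many $\alpha\in P,$ and $\gamma-\beta\in P$ for all but countably many $\gamma\in R.$ Hence $Q-Q\subseteq\Gamma.$ Both projections of $Q$ have countable complement, so $\Gamma$ projects onto $G$ and onto $H(K).$

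The group $N=\{h:(0,h)\in\Gamma\}$ is finite, its order being bounded by the size of the fibres of $P.$ Put $N'=\{g:(g,0)\in\Gamma\}.$ For $g\in N'$ there is $(a_1,a_1')\in P$ with $a_1\notin B\gen g$ and $(a_1+g,a_1')\in P.$ By \ref{main}(i), $a_1+g\in B\gen{a_1},$ so $g\in B$ by exchange. Thus $N'$ is countable, and $\Gamma$ induces an isomorphism $G/N'\cong(H/N)(K).$ \qed

\subsection{Remark}
The universal cover of $\C^\times$ in \cite[\S3]{Z} shows that the fibres in \ref{main} and the kernel in \ref{group} can be infinite. The flat pregeometries of Hrushovski's construction \cite{Hr} are not locally modular and contain no group configuration, so by \ref{main} they do not occur as the pregeometry of $\M.$ The example in \cite{PZ} was verified for a different list of axioms.

A notion of analytic Zariski structure intended to include exponentiation must therefore relax some of the assumptions used here. Our results do not decide whether $\C_{\exp}$ is quasiminimal, or whether it is isomorphic to a pseudo-exponential field.

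\end{document}
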